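# The spectra of positive operators and the Huijsmans–de Pagter problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which compact sets are spectra of positive operators on Banach lattices. Besides symmetry and cyclicity of the peripheral part, there is one further condition: at a finite peripheral spectrum, the set may touch the spectral circle at most quadratically. Every set satisfying these conditions occurs on each $\ell^p$, $1\le p<\infty$. We also answer the question of Huijsmans and de Pagter in the negative: a positive operator with spectrum $\{1\}$ need not dominate the identity.

## 1. Introduction

Convergence theorems for positive semigroups, such as those of Dobrick and Glück [DG], rest on two spectral facts. The peripheral spectrum of a power-bounded positive operator of spectral radius one is *cyclic*: with $\lambda$ it contains every $\lambda^k$, $k\in\mathbb Z$. And a doubly power-bounded operator with spectrum $\{1\}$ is the identity. We ask what positivity alone implies.

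**What does positivity say about the spectrum?** Lotz [Lo] and Krieger [Kr] proved cyclicity under growth conditions; see [Gl] for later work. Dobrick [Do] recently proved it for all positive operators, settling the cyclicity conjecture. These results concern only the spectral circle. For primitive matrices, Boyle and Handelman [BH] characterised the possible nonzero spectra, using trace conditions. We solve the inverse spectral problem for arbitrary positive operators. By scaling, it suffices to consider spectral radius one.

**Theorem A.** *Let $K\subset\mathbb C$ be compact with $\max_{z\in K}|z|=1$, put $P=K\cap\mathbb T$, and let $1\le p<\infty$. The following are equivalent.*

1. *$K$ is the spectrum of a positive operator on some complex Banach lattice.*
2. *$K$ is the spectrum of a positive operator on $\ell^p$.*
3. *$K$ is invariant under complex conjugation, $P$ is cyclic, and for some $c>0$,*
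$$1-|z|\ \ge\ c\,\operatorname{dist}(z,P)^2\qquad(z\in K).\tag{1}$$

For example, $\{1,\lambda,\bar\lambda\}$ occurs for every $|\lambda|<1$, and so does $\{1\}\cup[-1,-\frac12]$. For $a>0$, the set $\{1\}\cup\{(1-n^{-a})e^{\pm i/n}:n\ge2\}$ occurs if and only if $a\le2$.

**What does the spectrum say about a positive operator?** More than thirty years ago, Huijsmans and de Pagter asked whether $T\ge0$ and $\sigma(T)=\{1\}$ imply $T\ge I$. This is true in finite dimensions. Zhang [Zh] proved that the hypotheses imply $T^k\ge aI$ for some $k\geq 1$ and $a>0$. Drnovšek [Dr] obtained $T\ge I$ when $n\|(T-I)^n\|^{1/n}\to0$, which covers the case where $1$ is a pole of the resolvent. In general the answer is no.

**Theorem B.** *For every $1\le p<\infty$ there is a positive contraction $T$ on $\ell^p$ such that $\sigma(T)=\{1\}$, $T-I$ is compact, and the matrix entry $T_{11}$ is zero.*

In particular, $e^{t(T-I)}$ is a positive contraction semigroup whose members all have spectrum $\{1\}$. It does not converge in norm, since the limit projection would have trivial kernel, forcing $T=I$. Thus "poles" cannot be replaced by "isolated spectral values" in [DG, Corollary 4.4].

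The cyclicity assertion in Theorem A is Dobrick's theorem. To my knowledge, the necessity of (1), the implication 3 ⇒ 2, and Theorem B are new. Section 2 proves necessity by making Dobrick's argument quantitative. The constructions rest on a Runge theorem for nonnegative matrices, proved in Section 3. It lets us move unwanted eigenvalues close to $1$ by attaching new, very weakly coupled states. Sections 4–6 provide the uniformity needed to realise infinite sets.

### Conventions

We write $\mathbb D(a,r)$ for an open disc, $\mathbb D=\mathbb D(0,1)$, and $\mu_q$ for the group of $q$-th roots of unity. Put
$$\Delta_\delta=\mathbb D(1-\delta,\delta)\quad(0<\delta\le1),\qquad \delta_n=2^{-n}.$$
A set is *symmetric* if it is invariant under conjugation. A function is *real* if $f(\bar z)=\overline{f(z)}$. Simple eigenvalues are algebraically simple.

Fix $p$. Matrices are finite, ordered entrywise, and normed as operators on $\ell^p$. For a matrix $B$, let $\widehat B=B\oplus I$ be its extension to the sequence space. We use three standard facts.

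**(F1)** An irreducible matrix $N\ge0$ is similar, through a positive diagonal matrix, to one of norm $r(N)$. Indeed, if $x,y$ are right and left Perron vectors, then $\big(N_{ij}x_j/(r(N)x_i)\big)$ is stochastic with invariant measure $(x_iy_i)$. It is therefore a contraction on the corresponding weighted $\ell^p$. By adding small positive entries, we see that any $N\ge0$ with $r(N)<\tau$ is similar in this way to a matrix of norm less than $\tau$.

**(F2)** For a matrix polynomial $F(w)=\sum F_jw^j$ and a matrix $B$, put $F(B)=\sum F_j\otimes B^j$. Triangularising $B$ shows that the eigenvalues of $F(B)$, with multiplicities, are those of the matrices $F(\beta)$ as $\beta$ runs through the eigenvalues of $B$. We call $F$ *nonnegative* if all $F_j\ge0$. In that case $\|B\|\le1$ implies $\|F(B)\|\le\|F(1)\|$. Composition is defined by $(F\circ H)(w)=F(H(w))$, and $(F\circ H)(B)=F(H(B))$.

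**(F3)** If $T_n\to T$ in norm and $T-I$ is compact, then $\sigma(T_n)\to\sigma(T)$ in the Hausdorff metric [Ne].

## 2. Necessity

We use two results from [Do, Theorem 2.3 and Appendix A].

**(D1)** If $0\le S\le T$ and $r(T)=1$, then $\sigma(S)\cap\mathbb T\subset\sigma(T)$.

**(D2)** For each $x$ in a Dedekind complete complex Banach lattice, there is an invertible operator $V$ such that $V|x|=x$, and $|Vy|=|y|$ and $V^{-1}y=\overline{V\bar y}$ for all $y$.

**Proposition 2.1.** *Let $T\ge0$ and $r(T)=1$. Let $\rho_j\omega_j\in\sigma(T)$, where $\rho_j>0$ and $\omega_j\in\mathbb T$. If positive integers $k_j$ satisfy $k_j^2(1-\rho_j)\to0$ and $\omega_j^{k_j}\to\mu$, then $\mu\in\sigma(T)$.*

*Proof.* As in [Do], we construct minorants of $T$ by averaging. The new ingredient is estimate (2).

After increasing $\rho_j$, we may assume that $\rho_j\omega_j\in\partial\sigma(T)$, so that it is an approximate eigenvalue. Passing to the bidual of an ultrapower preserves the spectrum. We may thus assume that the lattice is Dedekind complete and that each $\rho_j\omega_j$ is an eigenvalue.

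Fix $j$ and suppress it. Let $Tx=\rho\omega x$ with $x\neq0$, and take $V$ from (D2). On the space of bounded operators define
$$\Psi(Q)=\bar\omega V^{-1}QV,\qquad \Lambda_k=1-\tfrac12(\Psi^k+\Psi^{-k}).$$
For $Q\ge0$ and $y\ge0$ we have $(\Lambda_kQ)y=Qy-\operatorname{Re}(\Psi^k(Q)y)$ and $|\Psi^k(Q)y|\le Qy$. Hence $\Lambda_k$ and $2-\Lambda_k$ preserve positivity. So do
$$e^{-t\Lambda_k}=e^{-2t}e^{t(2-\Lambda_k)}\quad(t\ge0)\qquad\text{and}\qquad k^2\Lambda_1-\Lambda_k=2\Lambda_1\sum_{i=1}^{k-1}(k-i)\Lambda_i.$$
The last equality is Fejér's identity. Differentiating in $t$ shows that $0\le e^{-t\Lambda_k}T\le T$.

Put $S(t)=e^{-t\Lambda_1}T$. Then $(-1)^iS^{(i)}(t)\ge0$ for all $i$. In particular, $S(1)\ge T-\Lambda_1T$. This gives $S(1)|x|\ge\rho|x|$, so $r(S(1))\ge\rho$.

For a positive vector $y$ and a positive functional $y'$, the function $\varphi(t)=\langle y',S(t)^ny\rangle$ is completely monotone by Leibniz's rule. Bernstein's theorem and Hölder's inequality give $\varphi(1)\le\varphi(0)^{1-1/t}\varphi(t)^{1/t}$ for $t\ge1$. Take suprema over unit $y,y'$, take $n$-th roots, and let $n\to\infty$. We obtain $r(S(t))\ge\rho^t$. Since
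$$e^{-t\Lambda_k}T=e^{t(k^2\Lambda_1-\Lambda_k)}S(tk^2)\ge S(tk^2),$$
it follows that
$$r(e^{-t\Lambda_k}T)\ge\rho^{tk^2}\qquad(t\ge1).\tag{2}$$

Next, $e^{-t\Lambda_k}=e^{-t(1-\Psi^k)/2}e^{-t(1-\Psi^{-k})/2}$. Each factor is an average of powers of an isometry, with the unimodal Poisson weights $\pi_n(t)=e^{-t/2}(t/2)^n/n!$. Therefore
$$\|(\Psi^k-1)e^{-t\Lambda_k}\|\le2\max_n\pi_n(t)\longrightarrow0\qquad(t\to\infty).\tag{3}$$

Restore $j$. Choose $t_j\to\infty$ with $t_jk_j^2(1-\rho_j)\to0$, and put $S_j=e^{-t_j\Lambda_{k_j}}T$, using $V_j$ and $\omega_j$. In an ultrapower, let $S=(S_j)$ and $W=(V_j^{k_j})$. Then $0\le S\le T$. By (2), $\|S^n\|\ge1$ for all $n$, so $r(S)=1$ and hence $1\in\sigma(S)$. By (3), $W^{-1}SW=\mu S$. Thus $\mu\in\sigma(S)$, and (D1) finishes the proof. ∎

**Proof of Theorem A, 1 ⇒ 3.** Positive operators are real, so $K$ is symmetric. Constant sequences in Proposition 2.1 show that $P$ is cyclic. If $P=\mathbb T$, then (1) holds with $c=1$. Otherwise, $P$ is a union of subgroups all missing a fixed arc, so $P\subset\mu_N$ for some $N$.

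Suppose (1) fails. Then there are $\lambda_j\in K\setminus P$ with $1-|\lambda_j|=o(\operatorname{dist}(\lambda_j,P)^2)$. After passing to a subsequence and possibly conjugating, we can write
$$\lambda_j=\rho_j\zeta e^{i\theta_j},\qquad \zeta\in P,\quad 0<\theta_j\to0,\quad 1-\rho_j=o(\theta_j^2).$$
For any $t>0$, Proposition 2.1 with $k_j=N\lceil t/(N\theta_j)\rceil$ gives $e^{it}\in K$. This contradicts $P\ne\mathbb T$. ∎

## 3. Moving eigenvalues of nonnegative matrices

Let $U$ be the open disc with diameter $(\alpha,\rho)$, where $0<\alpha<\rho<1$, and let $u$ be its centre. Put $X=\widehat{\mathbb C}\setminus U$. Let $\mathcal H$ be the space of real functions that are holomorphic near $X$ and vanish at infinity, with the supremum norm on $X$. For $0\le s\le u$ define:

- $\Omega_s=\mathbb D(s,\rho-s)$, a disc containing $U$;
- $\mathcal C_s$, the set of $G\in\mathcal H$ whose expansion $\sum_{n\ge0}g_n(z-s)^{-n-1}$ at infinity has all $g_n\ge0$;
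- $\mathcal P_s$, the closure in $\mathcal H$ of the *transfer functions* $c^{\mathsf T}(z-A)^{-1}b$, where $A$ is a matrix with $A\ge sI$ and $\sigma(A)\subset U$, and $b,c\ge0$ are vectors.

We will prove $\mathcal C_s\subset\mathcal P_s$. For related approximation by polynomials with nonnegative coefficients, see Nussbaum and Walsh [NW]. We begin with two observations.

**(R)** *Let $V$ be bounded, open and convex, and let $v\in V$. Let $h$ be holomorphic and zero-free near $\widehat{\mathbb C}\setminus V$, with $h(\infty)=1$. There are functions $\tilde h$, holomorphic and zero-free on $\widehat{\mathbb C}\setminus\{v\}$, for which $(z-v)^2(h-\tilde h)$ is arbitrarily small, uniformly off $V$. If $V$ is symmetric and $v,h$ are real, then $\tilde h$ can be chosen real.*

Indeed, outside a compact convex subset of $V$ we can write $\log h=a/(z-v)+g(z)/(z-v)^2$, with $g$ holomorphic, also at infinity. Approximate $g$ by polynomials in $1/(z-v)$ using Runge's theorem, and exponentiate.

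**(P)** *Let $\eta>0$ and $0<R_0<\tau-s$. If $g$ is real, holomorphic and sufficiently small on $\{|z-s|\ge R_0\}\cup\{\infty\}$, then $(\eta+g(z))/(z-\tau)$ has nonnegative coefficients in powers of $1/(z-s)$.*

Indeed, if $g=\sum g_i(z-s)^{-i}$, these coefficients are $(\tau-s)^n\big(\eta+\sum_{i\le n}g_i(\tau-s)^{-i}\big)$, and $|g_i|\le R_0^i\sup|g|$.

**Lemma 3.1.** *Let $0\le s\le u$. Let $J\subset\Omega_s$ be a symmetric set of $d\ge0$ points, and let $M$ be a real polynomial without zeros in $J\cup\{1\}$. There is $R<\rho-s$, with $J\subset\mathbb D(s,R)$, having the following property. For every $\theta>0$ there are $\phi_0,\dots,\phi_d\in\mathcal C_s$, holomorphic and bounded by $\theta$ on $|z-s|\ge R$, such that*
$$\chi_\beta(z)=z-\beta-M(\beta)\sum_{j=0}^d\beta^j\phi_j(z)\tag{4}$$
*has no zero outside $U$ when $\beta\in J$. Moreover, $\chi_1$ has exactly one zero outside $U$; it is simple and does not lie on $\partial U$.*

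*Proof.* Choose $R_0<\tau-s<R<\rho-s$ so that $V=\mathbb D(s,R_0)$ contains $J\cup\{u\}$. Then $\tau\in U$. For $\beta\in J\cup\{1\}$ and small $\eta>0$, factor
$$z-\beta-M(\beta)\sum_{j=0}^d\frac{\eta\beta^j}{z-\tau}=\frac{(z-\beta')(z-\tau_\beta)}{z-\tau},$$
where $\beta'\to\beta$ and $\tau_\beta\to\tau$ as $\eta\to0$. Fix $\eta$ so small that all $\tau_\beta\in U$, that $\beta'\in V$ for $\beta\in J$, and that $\beta'\notin\overline U$ for $\beta=1$. Require also $\eta/|z-\tau|\le\theta/2$ on $|z-s|\ge R$.

For $\beta\in J$, apply (R) with $v=u$ to $h_\beta=(z-\beta')/(z-u)$, making the choices compatible with conjugation. Put
$$g_\beta=(z-u)(z-\tau_\beta)(h_\beta-\tilde h_\beta)\quad(\beta\in J),\qquad g_1=0.$$
The Vandermonde system $M(\beta)\sum_j\beta^j\varepsilon_j=g_\beta$, for $\beta\in J\cup\{1\}$, has a unique solution. The functions $\varepsilon_j$ are real, holomorphic on $\widehat{\mathbb C}\setminus\{u\}$, and as small as we wish off $V$.

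Set $\phi_j=(\eta+\varepsilon_j)/(z-\tau)$. These functions satisfy the required bound and belong to $\mathcal C_s$ by (P). For $\beta\in J$,
$$\chi_\beta=\frac{(z-u)(z-\tau_\beta)}{z-\tau}\,\tilde h_\beta,$$
which has no zero outside $U$. For $\beta=1$, the original factorisation is unchanged. ∎

**Theorem 3.2 (positive Runge theorem).** *For $0\le s\le u$, we have $\mathcal C_s\subset\mathcal P_s$.*

*Proof.* Direct sums show that $\mathcal P_s$ is a closed convex cone. The matrices $\left(\begin{smallmatrix}A_1&b_1c_2^{\mathsf T}\\0&A_2\end{smallmatrix}\right)$ show that it is closed under products. Taking Schur complements in $\left(\begin{smallmatrix}a&c^{\mathsf T}\\b&A\end{smallmatrix}\right)$ and passing to limits gives
$$a\ge s,\quad\Phi\in\mathcal P_s,\quad z-a-\Phi(z)\ne0\text{ outside }U\quad\Longrightarrow\quad\frac1{z-a-\Phi}\in\mathcal P_s.\tag{5}$$

Let $\ell$ be any continuous real-linear functional on $\mathcal H$ that is nonnegative on $\mathcal P_s$. Extend it complex-linearly to $\mathcal H+i\mathcal H$, and put $\psi(w)=\ell\big((\,\cdot-w)^{-1}\big)$. This function is holomorphic on $U$. By Cauchy's formula,
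$$\ell(G)=\frac1{2\pi i}\oint\psi(w)G(w)\,dw\qquad(G\in\mathcal H),\tag{6}$$
where the contour is a circle just inside $\partial U$.

Call $t\in[s,u]$ *good* if every such $\psi$ extends holomorphically to $\Omega_t$ and has nonnegative Taylor coefficients at $t$. The point $u$ is good, because $(z-u)^{-n-1}\in\mathcal P_s$ for all $n\geq0$.

If $t$ is good, we can move the contour in (6) to a circle just inside $\partial\Omega_t$. Termwise integration then gives $\ell\ge0$ on $\mathcal C_t$. By the Hahn–Banach theorem, $\mathcal C_t\subset\mathcal P_s$. It therefore suffices to prove that $s$ is good.

Let $t$ be good and let $a\in[s,t)\cap\Omega_t$. Apply Lemma 3.1 at $t$, with $J=\{a\}$ and $M=1$. Then $\Phi=\phi_0+a\phi_1\in\mathcal C_t\subset\mathcal P_s$. By (5), all powers of $G=(z-a-\Phi)^{-1}$ lie in $\mathcal P_s$. For small $\theta$, the function $G$ is holomorphic on $|z-t|\ge R$. Hence, as $\theta\to0$,
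$$0\le\ell(G^{n+1})=\frac1{2\pi i}\oint_{|w-t|=R}\frac{\psi(w)\,dw}{(w-a-\Phi(w))^{n+1}}\longrightarrow\frac{\psi^{(n)}(a)}{n!}.$$
So the Taylor coefficients of $\psi$ at $a$ are nonnegative. Since $\psi$ is holomorphic near $[a,\rho)$, Pringsheim's theorem shows that this Taylor series has radius at least $\rho-a$. Thus $a$ is good.

Each step may have any length less than $\rho-u$, so finitely many steps reach $s$. ∎

**Lemma 3.3 (moving eigenvalues).** *Let $0<\delta'\le\delta\le1$, and let $J\subset\Delta_\delta$ be finite and symmetric. Let $M$ be a polynomial with nonnegative coefficients and no zeros in $J\cup\{1\}$. There are a disc $U$ as above, with $\overline U\subset\Delta_{\delta'}$, and nonnegative matrix polynomials*
$$E_n(\beta)=\begin{pmatrix}\beta&M(\beta)c_n(\beta)^{\mathsf T}\\ b_n&A_n\end{pmatrix}$$
*with the following properties.*

- **(a)** *$\sigma(A_n)\subset U$, $\|A_n\|\le\rho<1$, and $\|A_n-I\|\le2\delta$.*
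- **(b)** *$\sigma(E_n(\beta))\subset U$ for every $\beta\in J$.*
- **(c)** *$\|E_n(B)-B\oplus(A_n\otimes I)\|\to0$, uniformly over matrices $B$ of all sizes with $\|B\|\le2$.*
- **(d)** *$E_n(1)$ has exactly one eigenvalue outside $U$, and it is simple. It extends to a real holomorphic eigenvalue branch $e_n(\beta)$ on a fixed disc about $1$, where $e_n(\beta)\to\beta$ uniformly.*

*Proof.* Put $s=1-\delta$. Choose $1-\delta'<\alpha<\rho<1$ with $J\subset\Omega_s$. Apply Lemma 3.1 with a small $\theta$. By Theorem 3.2 and Rouché's theorem, we may replace each $\phi_j$ by a transfer function
$$\phi_j(z)=y_j^{\mathsf T}(z-D_j)^{-1}x_j,\qquad D_j\ge sI,\quad\sigma(D_j)\subset U,\quad x_j,y_j\geq0.$$
We retain the assertions about zeros, and we have $|\phi_j|\le2\theta$ outside $\Omega_s$.

Put $t=\theta^{-1/3}$ and consider the nonnegative matrix
$$N_j=\begin{pmatrix}0&ty_j^{\mathsf T}\\tx_j&D_j-sI\end{pmatrix}.$$
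A real eigenvalue $r\ge\rho-s$ would satisfy $r=t^2\phi_j(s+r)\le2\theta^{1/3}$. For small $\theta$ this is impossible, so $r(N_j)<\rho-s$. By (F1), a diagonal change of coordinates that preserves $\phi_j$ gives
$$\|D_j-sI\|\le\rho-s,\qquad\|x_j\|,\ \|y_j^{\mathsf T}\|\le\theta^{1/3}.$$

Let $A=\bigoplus_jD_j$, $b=(x_j)_j$ and $c(\beta)=(\beta^jy_j)_j$. The resulting matrix polynomial satisfies
$$\det(z-E(\beta))=\det(z-A)\,\chi_\beta(z).$$
Let $\theta$ run through a sequence of sufficiently small numbers tending to zero. Since $d$ and $M$ are fixed, (a)–(c) follow. For (d), use the assertion about $\chi_1$, and apply Rouché's theorem to (4) on $|z-1|<(1-\rho)/2$, for $|\beta-1|<(1-\rho)/4$. ∎

**Proof of Theorem B.** Start with the $1\times1$ matrix $B_0=(0)$. Suppose $B_m\ge0$, $\|B_m\|<1$ and $\sigma(B_m)\subset\Delta_{\delta_m}$. Apply Lemma 3.3 with $J=\sigma(B_m)$, $M=1$, $\delta=\delta_m$ and $\delta'=\delta_{m+1}$. For large $n$, the nonnegative matrix $B_{m+1}=E_n(B_m)$ satisfies
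$$\|B_{m+1}\|<1,\qquad\sigma(B_{m+1})\subset\Delta_{\delta_{m+1}},\qquad\|\widehat B_{m+1}-\widehat B_m\|\le3\delta_m.$$
Its upper left corner is $B_m$. Thus $\widehat B_m$ converges in norm to a positive contraction $T$ with $T_{11}=0$. Each $\widehat B_m-I$ has finite rank, so $T-I$ is compact. By (F3), $\sigma(T)=\{1\}$. ∎

## 4. Uniform estimates near the unit circle

To realise spectra that approach the circle tangentially, we need matrix polynomials that confine all eigenvalues near $1$, yet can produce every point of a fixed disc $\Delta_\delta$, $\delta<1$, that is sufficiently close to $1$.

Put $\kappa(z)=(1+z)/(1-z)$. Then
$$\operatorname{Re}\kappa(z)=\frac{1-|z|^2}{|1-z|^2},\qquad\Delta_\delta=\{\operatorname{Re}\kappa>\delta^{-1}-1\}.$$

A *$\delta$-clock* is a nonnegative matrix polynomial $F$ such that:

- $1$ is a simple eigenvalue of $F(1)$, and all other eigenvalues lie in $\Delta_\delta$;
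- the holomorphic eigenvalue branch $f$ of $F$ with $f(1)=1$ satisfies $f'(1)>0$.

The branch $f$ is real. Define $\gamma(F)\in\mathbb R$ by
$$\kappa(f(w))=\frac{\kappa(w)}{f'(1)}+\gamma(F)+O(|w-1|).\tag{7}$$
This number depends continuously on $f'(1)$ and $f''(1)$. Formula (7) implies that, for any $\delta$, we have $f(\Delta_\varepsilon)\subset\Delta_\delta$ when $\varepsilon$ is small. If $F$, $H$ and $F\circ H$ are clocks, it also gives
$$\gamma(F\circ H)=\gamma(F)+\gamma(H)/f'(1).\tag{8}$$

**Lemma 4.1.** *For $0<\varepsilon<1$ there is an $\varepsilon$-clock $H$ with $\gamma(H)<\varepsilon$, $\|H(1)\|=1$, and $\sigma(H(w))\subset\mathbb D(1,\varepsilon)$ for all $|w|\le1$.*

*Proof.* We will take $H(w)=A+wbc^{\mathsf T}$. If $G(z)=c^{\mathsf T}(z-A)^{-1}b$, then
$$\det(z-H(w))=\det(z-A)(1-wG(z)).\tag{9}$$
The eigenvalue branch will thus be the local inverse of $1/G$.

Suppose $G(z)=\sum_{n\geq1} k_nz^{-n}$ converges near $1$, where $(k_n)$ is a probability distribution with mean $\mu$ and variance $\varsigma^2$. For $z=e^y$ and $w=1/G(z)$, we have $\log w=\mu y-\varsigma^2y^2/2+O(y^3)$. Since $\kappa(e^y)=-2/y+O(y)$, it follows that
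$$\kappa(z)=\mu\kappa(w)+\varsigma^2/\mu+O(y).$$
So the constant in (7) is $\varsigma^2/\mu$.

*Step 1: a distribution.* Choose a nonnegative Schwartz function $a(t)=\int\hat a(\xi)e^{it\xi}d\xi$, with $\hat a$ smooth and supported in $[-\varepsilon/2,\varepsilon/2]$, and with $a(0),a(1)>0$. The square of the Fourier transform of a narrow, even, nonnegative bump function will do. For a large integer $m$, put
$$k_n=Z_m^{-1}e^{-n/m}a(n-m)\qquad(n\ge1),$$
where $Z_m$ normalises the sum to one. By dominated convergence, $Z_m\to e^{-1}\sum_{i\in\mathbb Z}a(i)>0$. Also, $\sum k_n(n-m)^2=O(1)$. Hence $\varsigma^2/\mu\to0$.

The function
$$G_0(z)=\sum_{n\ge1}k_nz^{-n}=Z_m^{-1}\int\hat a(\xi)e^{-im\xi}\frac{e^{-1/m+i\xi}}{z-e^{-1/m+i\xi}}\,d\xi$$
continues holomorphically off the arc $\Gamma=\{e^{-1/m+i\xi}:|\xi|\le\varepsilon/2\}$. For large $m$, this arc lies in $\mathbb D(1,3\varepsilon/4)$. Integration by parts gives $G_0=O(1/m)$ uniformly on $|z-1|\ge\varepsilon$. Fix a large $m$ such that $|G_0|\le1/2$ there and $\varsigma^2/\mu<\varepsilon$.

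*Step 2: removing the other solutions of $G=1$.* Since $k_m,k_{m+1}>0$, the only zero of $1-G_0$ in $|z|\ge1$ is the simple zero $1$. Choose $R_0<1$ so close to $1$ that
$$V=\mathbb D(0,R_0)\cap\mathbb D(1,\varepsilon)$$
contains $\Gamma$, and $1-G_0$ has no other zero outside $V$. Choose
$$1-\varepsilon<\alpha<v<R_0<\tau<\rho<1.$$
The disc $U$ with diameter $(\alpha,\rho)$ lies in $\Delta_\varepsilon\cap\mathbb D(1,\varepsilon)$.

Put $G_1=(1-\eta)G_0+\eta(1-\tau)/(z-\tau)$, so that $G_1(1)=1$. For small $\eta>0$, Rouché's theorem shows that $\frac{z-\tau}{z-v}(1-G_1)$ has exactly two zeros outside $V$. Both are simple: they are $1$ and a real number $\tau'\in U$ near $\tau$. Thus
$$1-G_1(z)=\frac{(z-1)(z-\tau')}{(z-v)(z-\tau)}\,h(z),$$
where $h$ is real and satisfies the hypotheses of (R).

Define $G_2$ by replacing $h$ with a real approximant $\tilde h$. Then
$$G_2=(1-\eta)G_0+\frac{\eta(1-\tau)+g(z)}{z-\tau},\qquad g=\frac{(z-1)(z-\tau')}{z-v}(h-\tilde h),$$
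and $g$ is arbitrarily small off $V$. The only singularities of $G_2$ are at $v,\tau\in U$. By (P), $G_2\in\mathcal C_0$. The only zero of $1-G_2$ outside $U$ is the simple zero $1$.

*Step 3: realisation.* By Theorem 3.2, approximate $G_2$ on $X$ by a transfer function $G=c^{\mathsf T}(z-A)^{-1}b$. Rescale $c$ so that $G(1)=1$. If the successive approximations are sufficiently close, then:

- the only zero of $1-G$ outside $U$ is the simple zero $1$;
- $|G|<1$ on $|z-1|\ge\varepsilon$;
- $G$ is as close to $G_0$ as we wish on $\mathbb D(1,1-\rho)$.

By (9), $H(w)=A+wbc^{\mathsf T}$ has all the required properties except possibly $\|H(1)\|=1$. The Frobenius normal form of $H(1)$ makes every $H(w)$ block triangular. Keep only the irreducible diagonal block that carries the eigenvalue $1$, and apply (F1). ∎

Given constants $C_j\ge2^j$ for $j\geq1$, define, for a matrix or operator $B$,
$$\nu_m(B)=\max\Big\{\tfrac12\|B\|,\ \max_{1\le j\le m}C_j^{-1}\sup_{|z-1|\ge4\delta_j}\|(z-B)^{-1}\|\Big\}.$$
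The value is infinite if one of these inverses does not exist. In particular, $\nu_0(B)=\|B\|/2$. We have $\nu_m(B\oplus B')=\max\{\nu_m(B),\nu_m(B')\}$. The Neumann series gives two further properties.

**(N1)** If $\|A\|\le1$ and $\|A-I\|\le2\delta_m$, then $\nu_m(A\otimes I)\le1/2$.

**(N2)** For $0<\theta<\theta'$ there is $\eta>0$, independent of the dimension, such that $\nu_m(B)\le\theta$ and $\|B'-B\|\le\eta$ imply $\nu_m(B')\le\theta'$.

**Proposition 4.2.** *For every $c>0$ there are constants $C_j\ge2^j$ and $\delta_m$-clocks $F_m$, $m\ge0$, such that*
$$\gamma(F_m)<c,\qquad\sup_{\|W\|\le1}\nu_m(F_m(W))<1.$$
*The supremum is over matrices $W$ of all sizes.*

*Proof.* Take $F_0(w)=w$. Suppose that $F_m$ and $C_1,\dots,C_m$ have been chosen. Apply Lemma 3.3 with $J=\sigma(F_m(1))\setminus\{1\}$, $M=1$, $\delta=\delta_m$ and $\delta'=\delta_{m+1}$. Put
$$F=e_n(1)^{-1}E_n\circ F_m.$$
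For large $n$, (F2) and parts (b) and (d) show that $F$ is a $\delta_{m+1}$-clock with $\gamma(F)<c$. Parts (a) and (c), together with (N1) and (N2), give $\sup_{\|W\|\le1}\nu_m(F(W))<1$.

Let $f$ be the branch of $F$. Choose $\varepsilon$ so small that $f(\Delta_\varepsilon)\subset\Delta_{\delta_{m+1}}$ and $\gamma(F)+\varepsilon/f'(1)<c$. Require also that, for $|\beta-1|<\varepsilon$,
$$\sigma(F(\beta))\subset\Delta_{\delta_{m+1}}\cup\{f(\beta)\}\subset\mathbb D(1,2\delta_{m+1}).$$
Take $H$ from Lemma 4.1 and set $F_{m+1}=F\circ H$. By (F2) and (8), this is a $\delta_{m+1}$-clock with $\gamma(F_{m+1})<c$. Since $H(W)$ is a contraction whenever $W$ is, the bound on $\nu_m$ persists.

It remains to choose $C_{m+1}$. We have $\sigma(F_{m+1}(w))\subset\mathbb D(1,2\delta_{m+1})$ for $|w|\le1$, and hence for $|w|\le r$ with some $r>1$. By Cauchy's estimates,
$$(z-F_{m+1}(w))^{-1}=\sum_{k\ge0}R_k(z)w^k,\qquad\|R_k(z)\|\le Cr^{-k},$$
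uniformly for $|z-1|\ge4\delta_{m+1}$. Substituting $W$ for $w$ bounds $(z-F_{m+1}(W))^{-1}$ on this set, independently of the contraction $W$. Choose $C_{m+1}\ge2^{m+1}$ larger than this bound. ∎

## 5. Operators with one prescribed pair of eigenvalues

Fix a root of unity $\zeta$ of order $q$. Let $Y=\ell^p(\mathbb N\times\mathbb Z_q)$, and let $\Pi$ be the cyclic shift in the second coordinate. We use the same letter for this shift on $\{1,\dots,d\}\times\mathbb Z_q$. The space $Y$ is the direct sum of the spaces $Y_\xi=\ker(\Pi-\xi)$, $\xi\in\mu_q$. The corresponding projections $Q_\xi=q^{-1}\sum_{k=0}^{q-1}\xi^{-k}\Pi^k$ are contractions.

Let $w\in\mathbb D\setminus\mathbb R$. A *$\delta$-model for $w$* is a matrix $B\ge0$, indexed by some $\{1,\dots,d\}\times\mathbb Z_q$ and commuting with $\Pi$, such that:

- $w$ is a simple eigenvalue, with eigenvector in $\ker(\Pi-\zeta)$;
- all eigenvalues other than $w,\bar w$ lie in $\Delta_\delta$.

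If $F$ is a matrix polynomial, then $F(B)$ again commutes with $\Pi$, and (F2) applies separately on each eigenspace of $\Pi$.

**Lemma 5.1.** *Let $w\in\mathbb D\setminus\mathbb R$.*

- **(a)** *Let $B$ be a $\delta$-model for $w$, let $0<\delta'\le\delta$, and let $\eta>0$. There is a $\delta'$-model $B'$ for $w$ with $\|B'-B\oplus(A\otimes I)\|<\eta$, where $\|A\|<1$ and $\|A-I\|\le2\delta$. If $\|B\|<1$, we can arrange $\|B'\|<1$.*
- **(b)** *For every $0<\delta\le1$ there is a $\delta$-model for $w$ of norm less than one.*
- **(c)** *Every $\delta$-model for $w$ extends to a continuous family of $\delta$-models, of the same size, for all $w'$ near $w$.*

*Proof.* Given a model $B$, put $J=\sigma(B)\setminus\{w,\bar w\}$. We first construct an auxiliary polynomial. Choose $k\ge1$ with $\operatorname{Re}w^k\le0$, and let
$$M(\beta)=(1+\beta)^2(\beta^k-w^k)(\beta^k-\bar w^k)+t(\beta-w)(\beta-\bar w).$$
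For a suitable small $t>0$, this polynomial has nonnegative coefficients, strictly positive constant and linear coefficients, and no zeros in $J\cup\{1\}$. It vanishes at $w$ and $\bar w$.

(a) Decrease $\delta'$ so that $w\notin\Delta_{\delta'}$, and apply Lemma 3.3 to $J$ and $M$. Since $M(w)=0$, the matrix $E_n(w)$ is block triangular with diagonal blocks $w$ and $A_n$. The analogous statement holds at $\bar w$. Hence $B'=E_n(B)$ works for large $n$.

(b) Take a large $N$ coprime to $q$, and let $Z$ be the tensor product of the cyclic shifts on $\mathbb Z_N$ and $\mathbb Z_q$. Its eigenvalues are the elements of $\mu_{Nq}$, all simple. The eigenvalue $\omega=e^{2\pi i/N}\zeta$ generates $\mu_{Nq}$ and has its eigenvector in $\ker(\Pi-\zeta)$.

Fix $r\in(|w|,1)$. For large $N$, the point $w/r$ is interior to the convex hull of $\mu_{Nq}$. Thus $w=g(\omega)$ for a polynomial $g(\beta)=\sum_{j<Nq}g_j\beta^j$ with all $g_j>0$ and $\sum g_j<1$. Perturb the values of $g$ on $\mu_{Nq}\setminus\{\omega,\bar\omega\}$ slightly and symmetrically, so that they differ from $w,\bar w$. The inequalities on the coefficients persist. Then $g(Z)$ is a $1$-model of norm less than one. Now apply (a).

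(c) Write $w'-w=a+bw$ with $a,b\in\mathbb R$. For a sufficiently large fixed $C$, the polynomial
$$g_{w'}(\beta)=\beta+a+b\beta+C|w'-w|M(\beta)$$
has nonnegative coefficients. It depends continuously on $w'$, satisfies $g_{w'}(w)=w'$, and is the identity when $w'=w$. The matrices $g_{w'}(B)$ form the required family. ∎

An *exact model for $w$* is a positive operator $T$ on $Y$ that commutes with $\Pi$ and satisfies
$$\{(z,\xi):\xi\in\mu_q,\ z\in\sigma(T|_{Y_\xi})\}=(\{1\}\times\mu_q)\cup\{(w,\zeta),(\bar w,\bar\zeta)\}.$$
If $g$ is a polynomial with nonnegative coefficients and $g(1)=1$, then $\Pi g(T)$ is positive, and
$$\sigma(\Pi g(T))=\mu_q\cup\{\zeta g(w),\overline{\zeta g(w)}\}.\tag{10}$$

**Proposition 5.2.** *Let $m\ge0$ and let $L\subset\mathbb D\setminus\mathbb R$ be compact. Suppose every $w\in L$ has a $\delta_m$-model $B$ with $\nu_m(B)<1$. Then there is a norm-compact set $\mathcal X\subset L\times\mathcal L(Y)$, projecting onto $L$, such that for each $(w,T)\in\mathcal X$ the operator $T$ is an exact model for $w$ with $\nu_m(T)\le1$.*

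For $m=0$, the hypothesis always holds by Lemma 5.1(b), and the final bound says $\|T\|\le2$.

*Proof.* For $n\ge m$ we construct compact sets $\mathcal X_n$ projecting onto $L$. They consist of pairs $(w,\widehat B)$, where $B$ is a $\delta_n$-model for $w$ with $\nu_m(B)<1$.

By Lemma 5.1(c) and (N2), each of the given models extends to a continuous family of such pairs over a compact relative neighbourhood in $L$. A finite subcover gives $\mathcal X_m$.

Given $\mathcal X_n$ and $w\in L$, choose $(w,\widehat B)\in\mathcal X_n$. By Lemma 5.1(a), (N1) and (N2), there is a $\delta_{n+1}$-model $B'$ for $w$ with $\nu_m(B')<1$ and $\|\widehat B'-\widehat B\|<3\delta_n$. Extend it over a small compact neighbourhood of $w$, and again take a finite subcover. This gives $\mathcal X_{n+1}$, with each of its points within $4\delta_n$ of $\mathcal X_n$.

Since $\sum\delta_n<\infty$, the union of the $\mathcal X_n$ is totally bounded. Hence
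$$\mathcal X=\bigcap_{k\ge m}\overline{\bigcup_{n\ge k}\mathcal X_n}$$
is compact and projects onto $L$. Each $(w,T)\in\mathcal X$ is a limit of pairs from sets $\mathcal X_n$ with $n\to\infty$. Thus $T$ is positive, commutes with $\Pi$, and differs from $I$ by a compact operator. Applying (F3) on each $Y_\xi$ shows that $T$ is an exact model for $w$. Finally, (N2) gives $\nu_m(T)\le1$. ∎

## 6. Sufficiency

The implication 2 ⇒ 1 in Theorem A is trivial. Assume that $K$ satisfies condition 3. We identify the spaces $Y$ with $\ell^p$ by enumerating their coordinates.

Call a family of positive operators on $\ell^p$ *admissible* if it is norm bounded, all its spectra lie in $K$, and its resolvents at each fixed $z\notin K$ are uniformly bounded. A norm-compact family of positive operators with spectra in $K$ is admissible. So is a finite union of admissible families. A family *covers* a set if that set lies in the union of its spectra.

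It suffices to cover $K$ by an admissible family. Indeed, choose a dense sequence $(\lambda_n)$ in $K$ and members $T_n$ with $\lambda_n\in\sigma(T_n)$. The $\ell^p$-direct sum $\bigoplus T_n$ is then a positive operator with spectrum exactly $K$.

### Step 1: sectors

Let
$$\Sigma=\{1-t+ty:\ 0\le t\le1,\ |y+\tfrac12|\le\tfrac14\}.$$
This set is compact and convex, and its interior $\Sigma^\circ$ contains $[0,1)$.

Let $\zeta\in P$ be a root of unity of order $q$, so that $\mu_q\subset K$. Let $L\subset K\cap\zeta\Sigma$ be compact. Apply Proposition 5.2 with $m=0$ to the set $\{w:|w^2+\frac12|\le\frac14\}$. Consider the operators
$$S=\Pi\big((1-t)I+tT^2\big),$$
where $(w,T)\in\mathcal X$, $0\le t\le1$, and $\lambda=\zeta(1-t+tw^2)\in L$. By (10), they form a compact admissible family covering $L$. Since $\|T\|\le2$ and $1-|\lambda|\ge t/4$, they satisfy
$$\|S-\Pi\|\le5t\le20(1-|\lambda|).\tag{11}$$

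### Step 2: the case $P=\mathbb T$

The open sets $\zeta\Sigma^\circ$, with $\zeta$ a root of unity, cover $\mathbb D$. Hence each compact set
$$\{\lambda\in K:\delta_{m+1}\le1-|\lambda|\le\delta_m\},\qquad m\ge0,$$
is a finite union of sets treated in Step 1. It is therefore covered by a compact admissible family $\mathcal F_m$. By (11), every member of $\mathcal F_m$ is within $20\delta_m$ of a permutation operator.

For $z\notin K$, the resolvent of any permutation operator has norm at most $1/\big|1-|z|\big|$. The Neumann series therefore bounds the resolvents at $z$ uniformly over $\mathcal F_m$ for all large $m$. Thus $\bigcup_m\mathcal F_m$ is admissible. Adding the bilateral shift, whose spectrum is $\mathbb T$, we cover $K$.

From now on, $P$ is a finite set of roots of unity.

### Step 3: compact subsets of $K\cap\mathbb D$

Let $L$ be such a set. Step 1 with $\zeta=1$ covers $L\cap\Sigma$. The set $\{w:w^2\in L\setminus\Sigma^\circ\}$ is a compact subset of $\mathbb D\setminus\mathbb R$. Apply Proposition 5.2 to it with $m=0$ and $\zeta=1$. By (10), the squares of the resulting operators form a compact admissible family covering $L\setminus\Sigma^\circ$.

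### Step 4: neighbourhoods of peripheral points

Fix $\zeta\in P$, of order $q$. Take $C_j$ and $F_m$ from Proposition 4.2, with the constant $c$ from (1). Let $f_m$ be the branch of $F_m$.

*Claim.* For each $m\geq1$ there is $r_m>0$ such that every nonreal $w\in\bar\zeta K$ with $|w-1|\le r_m$ has a $\delta_m$-model $B$ with $\nu_m(B)<1$.

Choose a disc $O$ about $1$ on which $f_m$ is injective. Make it so small that, for $\beta\in O$, the eigenvalue $f_m(\beta)$ of $F_m(\beta)$ is simple and all others lie in $\Delta_{\delta_m}\setminus f_m(O)$. Choose $\varepsilon$ with $\Delta_\varepsilon\subset O$ and $f_m(\Delta_\varepsilon)\subset\Delta_{\delta_m}$.

If $r_m$ is small, then $w=f_m(w')$ for a nonreal $w'\in O$. Moreover, $\zeta$ is the point of $P$ nearest to $\zeta w$. Condition (1) therefore gives
$$\operatorname{Re}\kappa(w)\ge c>\gamma(F_m).$$
After decreasing $r_m$, formula (7) yields $\operatorname{Re}\kappa(w')>0$, that is, $|w'|<1$.

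By Lemma 5.1(b), there is an $\varepsilon$-model $W$ for $w'$ with $\|W\|<1$. By (F2) and the choice of $O$ and $\varepsilon$, the matrix $B=F_m(W)$ is a $\delta_m$-model for $w$. Proposition 4.2 gives $\nu_m(B)<1$. This proves the claim.

We may assume that $r_m\downarrow0$, that $r_1<1$, and that $\zeta$ is the only point of $P$ within distance $r_1$ of $\zeta$. Then
$$L_m=\{w\in\bar\zeta K\setminus\Sigma^\circ:\ r_{m+1}\le|w-1|\le r_m\}$$
is a compact subset of $\mathbb D\setminus\mathbb R$. Apply Proposition 5.2 to it. By (10), the resulting operators $\Pi T$ form a compact admissible family $\mathcal G_m$ covering $\zeta L_m$. They satisfy $\nu_m(T)\le1$, and in particular $\|\Pi T\|\le2$.

Let $z\notin K$, and choose $j\geq1$ with $\operatorname{dist}(z,\mu_q)\ge4\delta_j$. For all $m\ge j$ and $\Pi T\in\mathcal G_m$,
$$\|(z-\Pi T)^{-1}\|=\Big\|\sum_{\xi\in\mu_q}\bar\xi\,(\bar\xi z-T)^{-1}Q_\xi\Big\|\le qC_j.$$
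The finitely many remaining families are admissible, so $\bigcup_m\mathcal G_m$ is admissible. Together with the family from Step 1 for $K\cap\zeta\Sigma$, it covers $\{\lambda\in K:|\lambda-\zeta|\le r_1\}$.

Since $P$ is finite, Steps 3 and 4 cover all of $K$ by finitely many admissible families. This completes the proof of Theorem A. ∎
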